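\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Bai}{{}^\omega\omega}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\DCR}{\mathsf{DC}(\mathbb{R})}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\SLO}{\mathsf{SLO}}
\newcommand{\Li}{\mathsf{L}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pI}{\mathbf{I}}
\newcommand{\pII}{\mathbf{II}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\leng}{\mathrm{lh}}
\newcommand{\conc}{{}^\smallfrown}
\newcommand{\res}{\restriction}
\newcommand{\pr}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
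\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Arbitrary reducibilities of finite width imply determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under determinacy, antichains in the Wadge hierarchy have at most two elements. We prove a converse in which only the number of reductions is restricted. Let $X$ be any infinite set with $|X\times X|=|X|$, and compare its subsets by means of an arbitrary $X$-indexed family of functions, or even of total relations. We show in $\ZF+\DC$ that if the sizes of the antichains have a finite bound, then all Suslin games are determined, and hence $\AD$ holds in $L(\RR)$. For families of functions on the Baire space which are coded in $L(\RR)$, such as the projective functions, the same hypothesis implies the determinacy of all Lipschitz and Wadge games, with arbitrary payoff sets.
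\end{abstract}

\maketitle

\section{Introduction}

Wadge \cite{wadge} compared subsets of the Baire space $\Bai$ by means of the set $\W$ of continuous functions and the set $\Li$ of Lipschitz functions with constant $1$, and he attached a game to each comparison. The determinacy of these games, denoted by $\AD^\W$ and $\AD^\Li$, gives for $\F=\W$ and $\F=\Li$ the \emph{semi-linear ordering principle}
\begin{equation}\tag{$\SLO^\F$}
\forall A,B\ (A\leq_\F B\ \vee\ \neg B\leq_\F A).
\end{equation}
In particular no three sets are pairwise incomparable. Hierarchies of the same shape were later obtained from the Borel functions \cite{AM}, the $\mathbf{\Delta}^0_2$-functions \cite{and06}, and many other collections of Borel and projective functions \cite{MR09,MR10}. Motto Ros \cite{MR11} constructed reduction games for large families of these collections, each with its own determinacy axiom. In all this work some form of determinacy is assumed in order to obtain a narrow hierarchy, which leads to the following problem.

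\begin{question}\label{qmain}
Can any notion of reduction produce a narrow hierarchy in the absence of determinacy?
\end{question}

Several instances have been considered. For continuous reductions, Solovay conjectured that $\SLO^\W$ implies $\AD$ if $V=L(\RR)$ (see \cite{and07}). Harrington \cite{harrington} and Hjorth \cite{hjorth} derived $\mathbf{\Pi}^1_1$- and $\mathbf{\Pi}^1_2$-determinacy from the Wadge comparability of the sets in those classes. Andretta \cite{and03,and06} showed that $\SLO^\W$, $\AD^\W$, $\AD^\Li$ and $\SLO$ for the $\mathbf{\Delta}^0_2$-functions are equivalent, assuming $\DCR$ and the axiom $\BP$ that all sets of reals have the Baire property. The corresponding problem for Borel reductions goes back to \cite{AM}. Question 2 of \cite{MR11} asks, under the same assumptions, whether $\AD^\W$ follows from the determinacy $\AD^\W_\xi$ of the games for functions which are continuous on a $\mathbf{\Delta}^0_\xi$-partition.

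We answer Question \ref{qmain} without any assumption on the nature of the reductions or on the topology of the space. A \emph{system of reductions} on a set $X$ is just an $X$-indexed family of total binary relations on $X$, for instance of functions. It has \emph{finite width} if, for some $n\in\omega$, there are no $n$ pairwise incomparable subsets of $X$.

\begin{theorem}[$\ZF+\DC$]\label{main}
Let $X$ be an infinite set with $|X\times X|=|X|$, and let $R$ be a system of reductions on $X$. If $R$ has finite width, or if $\SLO^R$ holds, then every Suslin set of reals is determined. Consequently $L(\RR)\models\AD$.
\end{theorem}

Some restriction on the number of reductions is needed, since the set of all functions from $X$ to $X$ trivially has finite width. As $\AD$ implies that $\Li$ has finite width, we obtain a characterization of $\AD$ in $L(\RR)$ which mentions neither games nor reals.

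\begin{corollary}[$\ZF+\DCR+V=L(\RR)$]
$\AD$ holds if and only if there is a system of reductions of finite width on some infinite set $X$ with $|X\times X|=|X|$.
\end{corollary}

The special case of Theorem \ref{main} in which $X=\Bai$ and the hypothesis is $\SLO^\W$ is Solovay's conjecture, in $\ZF+\DCR$. Our second theorem concerns all sets of reals, whether or not they belong to $L(\RR)$. It applies in particular to every set of projective functions containing $\Li$.

\begin{theorem}[$\ZF+\DCR$]\label{second}
Let $\F\supseteq\Li$ be a set of functions from $\Bai$ to $\Bai$ which is coded in $L(\RR)$, and let $1\leq\xi<\omega_1$. The following are equivalent:
\begin{enumerate}[i)]
\item $\F$ has finite width;
\item $\SLO^\F$;
\item $\AD^\Li$;
\item $\AD^\W$;
\item $\AD^\W_\xi$.
\end{enumerate}
\end{theorem}

So the width of such a reducibility is either at most two or not finite. Question 2 of \cite{MR11} has a positive answer at all levels, and $\BP$ is not needed.

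The proof of Theorem \ref{main} follows the route from partition properties to determinacy found by Kechris, Kleinberg, Moschovakis and Woodin \cite{KKMW}, and it ends with a theorem of Kechris and Woodin \cite{KW}. We adapt the proof of Moschovakis' Coding Lemma \cite{mos} and Martin's method for proving partition relations (see \cite{jackson}). In their usual form these arguments need winning strategies, and our hypothesis supplies none. We replace them by one property of systems of reductions, \emph{decisiveness}, which follows from finite width by a diagonal argument and a product construction. Decisiveness gives a partition relation only for colourings which compare two monotone ordinal functions. We then arrange the auxiliary game for a Suslin set so that no other colourings occur.

Section \ref{secprel} fixes the notation. In Section \ref{secdec} we obtain a decisive system, and in Section \ref{sechom} we use it to prove the partition theorem. Section \ref{secsus} completes the proof of Theorem \ref{main}. Section \ref{secapp} contains the proof of Theorem \ref{second} and the applications to reduction games. The last section lists the cases which our methods leave open.

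\section{Preliminaries and notation}\label{secprel}

We work in $\ZF$, and indicate every use of choice. Elements of $\Bai$ are called reals. Throughout, $X$ is an infinite set with a fixed bijection $\pr{\cdot,\cdot}\colon X\times X\to X$. We write $x=\pr{x_0,x_1}$ and $\neg A=X\setminus A$, and $\chi_A$ is the characteristic function of $A$. For $a\in X$ the map $x\mapsto\pr{a,x}$ is injective and not surjective, so we may regard $\omega$ as a subset of $X$. When $X=\Bai$ the pairing and the copy of $\omega$ are taken to be recursive.

\begin{defin}
A \emph{system of reductions} on $X$ (briefly, a \emph{system}) is a family $R=\pr{R_p\mid p\in X}$ of binary relations on $X$ such that $R_p(x)=\{y\mid (x,y)\in R_p\}$ is nonempty for all $p,x\in X$. The relation $R_p$ \emph{reduces} $A$ to $B$ if
\[ x\in A\iff y\in B\qquad\text{whenever } y\in R_p(x). \]
We write $A\leq_R B$ if some $R_p$ reduces $A$ to $B$. An \emph{antichain} is a family of sets $A_i$ such that $A_i\not\leq_R A_j$ for all $i\neq j$.
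\end{defin}

We do not require $\leq_R$ to be reflexive or transitive. Relations have been used as reductions before, for instance in \cite{pequignot}. Here they will be needed even if one starts from a system of functions.

A set $\F$ of functions from $\Bai$ to $\Bai$ is \emph{coded in $L(\RR)$} if there is a function $U\colon\Bai\times\Bai\to\Bai$ in $L(\RR)$ such that every member of $\F$ is of the form $U_p=U(p,\cdot)$. We regard $U$ as a system. If $\F$ has finite width or satisfies $\SLO$, then so does $U$.

A set $A\subseteq\Bai$ is \emph{determined} if one of the players has a winning strategy in the game where $\pI$ and $\pII$ alternately play the digits of a real $z$, and $\pI$ wins when $z\in A$. It is \emph{Suslin} if $A=p[T]$ for a tree $T$ on $\omega\times\lambda$, for some ordinal $\lambda$. For $C\subseteq\Bai\times\Bai$, let $G(C)$ be the game in which the players alternately play the digits of reals $a$ and $b$ respectively, $\pI$ moving first, and $\pII$ wins when $(a,b)\in C$. The functions induced by strategies for $\pII$ are exactly the members of $\Li$, and those induced by strategies for $\pI$ are contractions. The Lipschitz game $G_\Li(A,B)$ is $G(\{(a,b)\mid a\in A\Leftrightarrow b\in B\})$.

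Recall that $\DCR$ implies $L(\RR)\models\DC$. The only deep result used in the proofs of Theorems \ref{main} and \ref{second} is the following.

\begin{theorem}[Kechris--Woodin \cite{KW}]\label{kw}
Assume $\ZF+\DC+V=L(\RR)$. If every Suslin set of reals is determined, then $\AD$ holds.
\end{theorem}

\section{Decisive systems}\label{secdec}

\subsection{Ranked sets}

A \emph{ranked set} is a pair $\bA=(\rho,A)$, where $\rho\colon X\to\Ord$ and $A\subseteq X$. Put $\neg\bA=(\rho,\neg A)$. We say that $R_p$ \emph{reduces} $(\rho,A)$ to $(\eta,B)$ if, whenever $v\in R_p(u)$,
\begin{equation}\label{ranked}
\rho(u)<\eta(v),\qquad\text{or}\qquad \rho(u)=\eta(v)\text{ and }(u\in A\iff v\in B).
\end{equation}
The notation $\leq_R$ extends accordingly. Given a system $R$, define a system $R^*$ by
\[ R^*_q(u)=\{y_1\mid y\in R_{q_1}(\pr{q,u})\}. \]
If $R$ consists of functions, so does $R^*$.

The next lemma shows that ranks can be eliminated. As in Solovay's jump operator (see \cite{and07}), each point names a reduction against which we try to diagonalize. The ranks tell us at which points this can be done without circularity.

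\begin{lemma}\label{elim}
Let $R$ be a system and let $\bA_i=(\rho_i,A_i)$, for $i<n$, be ranked sets. There are sets $B_i\subseteq X$ such that for all $i,j<n$:
\begin{enumerate}[i)]
\item if $B_i\leq_R B_j$, then $\bA_i\leq_{R^*}\bA_j$;
\item if $\neg B_i\leq_R B_j$, then $\neg\bA_i\leq_{R^*}\bA_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w=(i,x)\in n\times X$ put $r(w)=\rho_i(x_1)$ and $c_0(w)=\chi_{A_i}(x_1)$. If $x_0=\pr{2j+\varepsilon,p}$ with $j<n$ and $\varepsilon<2$, let $\varepsilon(w)=\varepsilon$, and call \emph{successors} of $w$ the pairs $(j,y)$ with $y\in R_p(x)$. Otherwise $w$ has no successors. Let $d(w)$ be the least $k\geq1$ for which there are $w^0=w,w^1,\dots,w^k$, each a successor of the previous one, with
\[ r(w^0)=\dots=r(w^{k-1})>r(w^k). \]
Put $d(w)=0$ if there is no such $k$. Say that $w'$ is \emph{earlier} than $w$ if $(r(w'),d(w'))$ is lexicographically smaller than $(r(w),d(w))$. This relation is well-founded, and the definition of $d$ gives two facts:
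\begin{enumerate}[(a)]
\item if $d(w)>0$, then $w$ has an earlier successor;
\item if $d(w)=0$ and $w'$ is a successor of $w$, then $r(w)\leq r(w')$, and in case of equality $d(w')=0$.
\end{enumerate}
Define $c\colon n\times X\to2$ by recursion, adding colours modulo $2$. If $d(w)=0$, let $c(w)=c_0(w)$. If $d(w)>0$, let $m$ be the least value of $c$ on the earlier successors of $w$, and let $c(w)=m+\varepsilon(w)+1$. In the second case $w$ has a successor $w'$ with $c(w')\neq c(w)+\varepsilon(w)$. Put $B_i=\{x\mid c(i,x)=1\}$.

Suppose that $R_p$ reduces $B_i$ to $B_j$, in which case let $\varepsilon=0$, or that it reduces $\neg B_i$ to $B_j$, in which case let $\varepsilon=1$. Put $q=\pr{2j+\varepsilon,p}$, take any $u\in X$, and let $w=(i,\pr{q,u})$. Every successor $w'=(j,y)$ of $w$ satisfies $c(w')=c(w)+\varepsilon$, so $d(w)=0$. By (b), $\rho_i(u)\leq\rho_j(y_1)$, and in case of equality $c_0(w')=c_0(w)+\varepsilon$. The elements of $R^*_q(u)$ are exactly these $y_1$. Hence $R^*_q$ reduces $\bA_i$, respectively $\neg\bA_i$, to $\bA_j$.
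\end{proof}

\subsection{From finite width to decisiveness}

\begin{defin}
Let $R$ be a system and $\rho\colon X\to\Ord$. We call $R_p$ \emph{$\rho$-nondecreasing} if $\rho(u)\leq\rho(v)$ whenever $v\in R_p(u)$, and we put
\[ \Fix_\rho(R_p)=\{\rho(u)\mid u\in X\text{ and }\rho(v)=\rho(u)\text{ for some }v\in R_p(u)\}. \]
A set $D$ of ordinals is \emph{$(R,\rho)$-positive} if it meets $\Fix_\rho(R_p)$ for every $\rho$-nondecreasing $R_p$. The system $R$ is \emph{decisive} if there is no $\rho$ with two disjoint $(R,\rho)$-positive sets.
\end{defin}

If $R$ is decisive, then applying the definition to $D$ and its complement in the range of $\rho$ gives:
\begin{equation}\tag{$*$}\label{dec}
\begin{gathered}
\text{for all $\rho$ and $D$ there is a $\rho$-nondecreasing $R_p$}\\
\text{such that $\Fix_\rho(R_p)\subseteq D$ or $\Fix_\rho(R_p)\cap D=\emptyset$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{product}
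Suppose that no system on $X$ is decisive. Then for every $n$ and every system $R$ there is a function $\rho$ with $2^n$ pairwise disjoint $(R,\rho)$-positive sets.
\end{lemma}

\begin{proof}
We use induction on $n$, for all systems at once. For $n=0$ take $\rho=0$ and the set $\{0\}$. Assume the statement for $n$, and let $R$ be given. Define a system $R'$ by
\[ R'_{\pr{p,b}}(a)=\{v_0\mid v\in R_p(\pr{a,b})\}. \]
Since $R'$ is not decisive, there are $\rho'$ and disjoint $(R',\rho')$-positive sets $E_0,E_1$. For $\varepsilon<2$ and $p,b\in X$ put
\[ Q_{\varepsilon,p}(b)=\{v_1\mid \exists a\,(v\in R_p(\pr{a,b})\ \wedge\ \rho'(v_0)=\rho'(a)\in E_\varepsilon)\}. \]
Let $R''_{\pr{\varepsilon,p}}=Q_{\varepsilon,p}$ if this relation is total, and let all the other members of $R''$ be the identity. By the inductive hypothesis there are $\rho''$ and pairwise disjoint $(R'',\rho'')$-positive sets $D_k$, for $k<2^n$. Fix an ordinal $\Omega$ above all values of $\rho''$, and put
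\begin{gather*}
\rho(\pr{a,b})=\Omega\cdot\rho'(a)+\rho''(b),\\
D_{\varepsilon,k}=\{\Omega\cdot\alpha+\beta\mid\alpha\in E_\varepsilon,\ \beta\in D_k\cap\Omega\}.
\end{gather*}
The sets $D_{\varepsilon,k}$ are pairwise disjoint. We check that each is $(R,\rho)$-positive.

Let $R_p$ be $\rho$-nondecreasing. For each $b$ the relation $R'_{\pr{p,b}}$ is $\rho'$-nondecreasing, so $Q_{\varepsilon,p}(b)\neq\emptyset$ by the positivity of $E_\varepsilon$. Thus $Q_{\varepsilon,p}$ is a member of $R''$. It is $\rho''$-nondecreasing, because its definition requires $\rho'(v_0)=\rho'(a)$. By the positivity of $D_k$ there are therefore $a$, $b$ and $v\in R_p(\pr{a,b})$ with $\rho'(v_0)=\rho'(a)\in E_\varepsilon$ and $\rho''(v_1)=\rho''(b)\in D_k$. Hence $\Fix_\rho(R_p)$ meets $D_{\varepsilon,k}$.
\end{proof}

\begin{proposition}\label{getdec}
If some system $R$ on $X$ has finite width or satisfies $\SLO^R$, then there is a decisive system on $X$.
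\end{proposition}

\begin{proof}
Suppose that no system is decisive. Given $n\geq2$, Lemma \ref{product} provides $\rho$ and pairwise disjoint $(R^*,\rho)$-positive sets $D_i$, for $i<n$. Put $\bA_i=(\rho,\rho^{-1}(D_i))$. Any reduction between ranked sets with rank function $\rho$ is $\rho$-nondecreasing.

If $R^*_q$ reduced $\bA_i$ to $\bA_j$ with $i\neq j$, then $\Fix_\rho(R^*_q)$ would miss $D_i$ by \eqref{ranked}. So the $\bA_i$ form an antichain, and Lemma \ref{elim} turns it into an antichain of $n$ subsets of $X$ for $\leq_R$. Thus $R$ does not have finite width.

Next let $\bB=(\rho,X)$. If $R^*_q$ reduced $\bA_0$ to $\bB$, then $\Fix_\rho(R^*_q)$ would be contained in $D_0$ and so would miss $D_1$. If it reduced $\neg\bB$ to $\bA_0$, then $\Fix_\rho(R^*_q)$ would miss $D_0$. Neither is possible, so $\SLO^R$ fails by Lemma \ref{elim}.
\end{proof}

\section{Constructing homogeneous sets}\label{sechom}

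In this section $R$ is a decisive system on $X$, and $\theta$ is an infinite ordinal which is a surjective image of $X$. Fix a surjection $\pi\colon X\to\theta+1$.

\subsection{Codes for choice sets}

We first assign to each $c\in X$ a set of \emph{children}:
\begin{itemize}
\item the children of $\pr{1,\pr{c,d}}$ are $c$ and $d$;
\item the children of $\pr{2,p}$ are the elements of $\bigcup_{u\in X}R_p(u)$;
\item the children of $\pr{3,\pr{p,w}}$ are the elements of $\bigcup_{\pi(w')<\pi(w)}R_p(\pr{3,\pr{p,w'}})$;
\item no other element has children.
\end{itemize}
Let $S_c$ be the set of all $y$ such that $\pr{0,y}$ can be reached from $c$ by passing to a child finitely many (possibly zero) times. Then $S_{\pr{0,y}}=\{y\}$, and if $c_0\neq0$ then $S_c$ is the union of the sets $S_d$ for $d$ a child of $c$. For $\xi\leq\theta$ put
\[ S_c^\xi=\{y\mid\exists w\,(\pi(w)=\xi\ \wedge\ \pr{w,y}\in S_c)\}. \]
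The following is our version of the Coding Lemma. The third clause above plays the part of the recursion theorem in Moschovakis' proof.

\begin{lemma}\label{coding}
For every sequence $\pr{Z_\xi\mid\xi<\theta}$ of nonempty subsets of $X$ there is $c\in X$ such that $\emptyset\neq S^\xi_c\subseteq Z_\xi$ for all $\xi<\theta$.
\end{lemma}

\begin{proof}
Call $c$ \emph{sound} if $S_c^\theta=\emptyset$ and $S^\xi_c\subseteq Z_\xi$ for all $\xi<\theta$. For sound $c$, let $\ell(c)\leq\theta$ be the least $\xi$ with $S^\xi_c=\emptyset$. We need a sound $c$ with $\ell(c)=\theta$. Put $\rho(c)=1+\ell(c)$ if $c$ is sound, and $\rho(c)=0$ otherwise. Let $R_p$ be given by \eqref{dec} for $\rho$ and $D=\{0\}$.

Suppose first that $0\notin\Fix_\rho(R_p)$. Then every $v\in R_p(u)$ is sound, whatever $u$ is, and $\ell(v)\geq\ell(u)$ if $u$ is sound. Hence $c=\pr{2,p}$ is sound, and $\ell(c)\geq\ell(u)$ for all sound $u$. If $\ell(c)<\theta$, pick $w$ with $\pi(w)=\ell(c)$ and $y\in Z_{\ell(c)}$. Then $u=\pr{1,\pr{c,\pr{0,\pr{w,y}}}}$ is sound and $\ell(u)>\ell(c)$, a contradiction. So $\ell(c)=\theta$.

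Suppose now that $\Fix_\rho(R_p)\subseteq\{0\}$. If $u$ is sound, then every $v\in R_p(u)$ is sound and $\ell(v)>\ell(u)$. Put $c^w=\pr{3,\pr{p,w}}$. We show by induction on $\pi(w)$ that $c^w$ is sound and $\ell(c^w)\geq\pi(w)$. By the inductive hypothesis, if $\pi(w')<\pi(w)$ then each $v\in R_p(c^{w'})$ is sound and has $S_v^{\pi(w')}\neq\emptyset$. The set $S_{c^w}$ is the union of these sets $S_v$, and every ordinal below $\pi(w)$ is some $\pi(w')$, so the claim follows. Finally take $w$ with $\pi(w)=\theta$.
\end{proof}

\begin{corollary}\label{reals}
If there is a decisive system on $X$, then $\Bai$ is a surjective image of $X$.
\end{corollary}

\begin{proof}
Take $\theta=\omega$. For each real $a$, Lemma \ref{coding} gives a $c$ with $S^n_c=\{a(n)\}$ for all $n$, and $c$ determines $a$.
\end{proof}

\subsection{Codes for ordinals}

Let $\mathfrak A$ be the structure with universe $X$, the pairing function, and the relations
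\[ y\in R_p(x),\qquad \pi(w)\leq\pi(w'),\qquad y\in S_c. \]
Definability will always allow parameters from $X$; thanks to the pairing function, one parameter is enough. The next construction is a simplified form of the norm on a complete inductive set \cite{mosind}.

\begin{lemma}\label{bounded}
There are a limit ordinal $\kappa$, a set $P\subseteq X$ and a surjection $y\mapsto|y|$ of $P$ onto $\kappa$ such that, writing $P_\beta=\{y\in P\mid |y|\leq\beta\}$:
\begin{enumerate}[i)]
\item if $\beta<\kappa$ and $Y\subseteq P$ is definable over $(\mathfrak A,P_\beta)$, then $\sup\{|y|\mid y\in Y\}<\kappa$;
\item $\cof(\kappa)>\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate as $\psi_n(y,a)$ the formulas with two free variables in the language of $\mathfrak A$ with an additional unary predicate. We define increasing sets $P_\alpha$ by recursion, writing $P_{<\alpha}=\bigcup_{\beta<\alpha}P_\beta$, and $|b|$ for the least $\beta$ with $b\in P_\beta$. The set $P_\alpha$ consists of the elements of $P_{<\alpha}$, the element $\pr{0,0}$, and all $\pr{n+1,\pr{a,b}}$ such that $b\in P_{<\alpha}$ and
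\[ \{y\mid(\mathfrak A,P_{|b|})\models\psi_n(y,a)\}\subseteq P_{<\alpha}. \]
Let $\kappa$ be least with $P_\kappa=P_{<\kappa}$, and let $P=P_{<\kappa}$. Then $\kappa>0$, and $|\cdot|$ maps $P$ onto $\kappa$.

Suppose that $Y\subseteq P$ is defined by $\psi_n(y,a)$ over $(\mathfrak A,P_\beta)$, and pick $b$ with $|b|=\beta$. Then $c=\pr{n+1,\pr{a,b}}$ belongs to $P_\kappa=P$. So $|c|<\kappa$ and $Y\subseteq P_{<|c|}$, which proves i). Taking $Y=P_\beta$ we get $\beta<|c|<\kappa$, so $\kappa$ is a limit ordinal.

For ii), let $g\colon\theta\to\kappa$, and apply Lemma \ref{coding} to $Z_\xi=\{y\in P\mid|y|=g(\xi)\}$. For the resulting $c$, the set $\bigcup_{\xi<\theta}S^\xi_c$ is a subset of $P$ definable over $\mathfrak A$. By i), $g$ is bounded.
\end{proof}

\subsection{A partition theorem}

\begin{defin}
Let $W$ be a well-ordered set and $C\subseteq\kappa$. A function $F\colon W\to\kappa$ is \emph{$C$-typical} if there is a strictly increasing $g\colon W\times\omega\to C$, where $W\times\omega$ is ordered lexicographically, such that $F(t)=\sup_n g(t,n)$ for all $t$. A function $\Phi\colon{}^W\kappa\to\Ord$ is \emph{monotone} if $\Phi(F)\leq\Phi(F')$ whenever $F\leq F'$ pointwise.
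\end{defin}

A $C$-typical function is strictly increasing, and its restriction to any subset of $W$ is again $C$-typical. Note that a monotone $\Phi$ is defined on all functions from $W$ to $\kappa$, increasing or not.

\begin{theorem}\label{partition}
Let $\kappa$ be as in Lemma \ref{bounded}. Let $W$ have order type $\nu$, where $\omega\cdot\nu\leq\theta$, and let $\Phi_0,\Phi_1\colon{}^W\kappa\to\Ord$ be monotone. There is a closed unbounded $C\subseteq\kappa$ such that the truth value of $\Phi_0(F)\leq\Phi_1(F)$ is the same for all $C$-typical $F$.
\end{theorem}

\begin{proof}
We may assume $W=\nu$. Put $\delta=\omega\cdot\nu$. For $c\in X$ and $\eta<\delta$, say that $c$ is \emph{defined at $\eta$} if $\emptyset\neq S^\eta_c\subseteq P$, and in that case let $c[\eta]=\min\{|y|\mid y\in S^\eta_c\}$. Let $m(c)$ be the least $\eta<\delta$ at which $c$ is not defined, or $\delta$ if there is none. If $m(c)=\delta$, define $F_c\colon\nu\to\kappa$ by
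\[ F_c(\xi)=\sup_n c[\omega\cdot\xi+n]. \]
The values are below $\kappa$ because $\cof(\kappa)>\omega$. Fix $\Omega$ above all values of $\Phi_1$, and put
\begin{gather*}
\rho(c)=\begin{cases} m(c)&\text{if }m(c)<\delta,\\ \delta+\Omega\cdot\Phi_0(F_c)+\Phi_1(F_c)&\text{if }m(c)=\delta,\end{cases}\\
D=\{\delta+\Omega\cdot\alpha+\beta\mid\alpha\leq\beta<\Omega\}.
\end{gather*}
If $m(c)=\delta$, then $\rho(c)\in D$ exactly when $\Phi_0(F_c)\leq\Phi_1(F_c)$. Let $R_p$ be given by \eqref{dec}. Since it is $\rho$-nondecreasing, $m(v)\geq m(c)$ whenever $v\in R_p(c)$.

For $\eta<\delta$ and $\beta<\kappa$ put
\begin{align*}
K(\eta,\beta)&=\{c\mid\forall\eta'\leq\eta\ (\emptyset\neq S^{\eta'}_c\subseteq P_\beta)\},\\
Y(\eta,\beta)&=\bigcup\{S^\eta_v\mid v\in R_p(c)\text{ for some }c\in K(\eta,\beta)\}.
\end{align*}
If $c\in K(\eta,\beta)$ and $v\in R_p(c)$, then $m(v)\geq m(c)>\eta$. Thus $Y(\eta,\beta)\subseteq P$. Moreover $Y(\eta,\beta)$ is definable over $(\mathfrak A,P_\beta)$ from $p$ and any $w$ with $\pi(w)=\eta$. By both parts of Lemma \ref{bounded},
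\[ h(\beta)=\sup\{|y|\mid y\in Y(\eta,\beta)\text{ for some }\eta<\delta\}<\kappa. \]
The function $h$ is nondecreasing and $\cof(\kappa)>\omega$, so
\[ C=\{\gamma<\kappa\mid\forall\beta<\gamma\ (h(\beta)<\gamma)\} \]
is closed and unbounded in $\kappa$.

Let $F$ be $C$-typical, as witnessed by $g\colon\delta\to C$. By Lemma \ref{coding} there is a $c$ such that $\emptyset\neq S^\eta_c\subseteq\{y\in P\mid|y|=g(\eta)\}$ for all $\eta<\delta$. Then $m(c)=\delta$, $F_c=F$, and $c\in K(\eta,g(\eta))$ for every $\eta<\delta$. Take any $v\in R_p(c)$. We have $m(v)=\delta$ and
\[ v[\eta]\leq h(g(\eta))<g(\eta+1)\qquad(\eta<\delta), \]
so $F_v\leq F_c$ pointwise. By monotonicity $\rho(v)\leq\rho(c)$. As $R_p$ is $\rho$-nondecreasing, equality holds, and $\rho(c)\in\Fix_\rho(R_p)$. The latter set is either contained in $D$ or disjoint from $D$, so the truth value of $\Phi_0(F)\leq\Phi_1(F)$ does not depend on $F$.
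\end{proof}

\section{Games for Suslin sets}\label{secsus}

We now prove Theorem \ref{main}. The auxiliary game below is that of \cite{KKMW}, with one change: player $\pII$ may \emph{lower} the ordinals she has already played. This makes the ranks of the positions monotone, as Theorem \ref{partition} requires.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{getdec} there is a decisive system on $X$. Let $A=p[T]$, where $T$ is a tree on $\omega\times\lambda$. Keeping only the ordinals which occur in the leftmost witness to $z\in A$ for some $z$, we may assume that $\lambda$ is infinite and a surjective image of $\Bai$. By Corollary \ref{reals} it is then a surjective image of $X$.

For $s\in{}^{<\omega}\omega$ and $z\in\Bai$ put
\[ T_s=\{t\in{}^{\leq\leng(s)}\lambda\mid(s\res\leng(t),t)\in T\},\qquad T_z=\bigcup_nT_{z\res n}, \]
and give these sets the Kleene--Brouwer order. Each $T_s$ is well-ordered, and $T_z$ is well-ordered if and only if $z\notin A$. The $T_s$ form a countable family of well-ordered subsets of the well-orderable set ${}^{<\omega}\lambda$. Hence there is an ordinal $\mu$ of cardinality $|\lambda|$ which is at least the order type of each of them. Apply Section \ref{sechom} with $\theta=\omega\cdot\mu$ to get $\kappa$. Since $\cof(\kappa)$ is a cardinal above $\theta$, every well-order of cardinality at most $|\lambda|$ embeds into every unbounded subset of $\kappa$.

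A \emph{position} is a pair $(s,f)$, where $s$ has even length and $f\colon T_s\to\kappa$ is arbitrary. For $i\in\omega$, a \emph{reply} to $(s,f,i)$ is a position $(s\conc i\conc j,f')$ such that $f'$ is strictly increasing and $f'(t)\leq f(t)$ for all $t\in T_s$. By recursion on $\alpha$, let $N_\alpha$ be the set of triples $(s,f,i)$ such that for every reply $(s',f')$ there are $i'\in\omega$ and $\beta<\alpha$ with $(s',f',i')\in N_\beta$. Let $\Phi_{s,i}(f)$ be the least $\alpha$ with $(s,f,i)\in N_\alpha$. If there is none, let $\Phi_{s,i}(f)=\infty$, where $\infty$ is a fixed ordinal above all the other values. Put $\Phi_s(f)=\min_i\Phi_{s,i}(f)$. Then:
\begin{enumerate}[(a)]
\item if $\Phi_{s,i}(f)<\infty$, every reply $(s',f')$ to $(s,f,i)$ has $\Phi_{s'}(f')<\Phi_{s,i}(f)$;
\item if $\Phi_{s,i}(f)=\infty$, some reply $(s',f')$ to $(s,f,i)$ has $\Phi_{s'}(f')=\infty$;
\item each $\Phi_{s,i}$ is monotone, because if $f\leq g$ then every reply to $(s,f,i)$ is a reply to $(s,g,i)$.
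\end{enumerate}

Suppose first that $\Phi_\emptyset(f_0)=\infty$ for some $f_0$. Using (b) and $\DC$, assign to each finite sequence of moves of $\pI$ a position $(s,f)$ with $\Phi_s(f)=\infty$, starting from $(\emptyset,f_0)$ and answering each move with a reply. The first coordinates define a strategy for $\pII$. Along a run $z$ which follows it we obtain strictly increasing functions $f_n\colon T_{z\res 2n}\to\kappa$, for $n\geq1$. For each $t\in T_z$ the values $f_n(t)$ do not increase with $n$, so they are eventually constant. The pointwise limit is a strictly increasing map from $T_z$ to $\kappa$. Hence $z\notin A$, and the strategy is winning.

Suppose now that $\Phi_\emptyset(f)<\infty$ for all $f$. By (c), Theorem \ref{partition} applies to $\Phi_{s,i}$ and $\Phi_{s,i'}$ for all $s$, $i$ and $i'$. Using countable choice and $\cof(\kappa)>\omega$, we find one closed unbounded $C$ which works for all these pairs. For each $s$, the preorder $\Phi_{s,i}(F)\leq\Phi_{s,i'}(F)$ on $\omega$ is then the same for all $C$-typical $F\colon T_s\to\kappa$. So there is a least $\sigma(s)\in\omega$ such that
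\[ \Phi_{s,\sigma(s)}(F)=\Phi_s(F)\quad\text{for all $C$-typical }F\colon T_s\to\kappa. \]
We claim that $\sigma$ is a winning strategy for $\pI$. If not, some $z\notin A$ follows $\sigma$. The well-order $T_z\times\omega$ embeds into $C$, so there is a $C$-typical $F\colon T_z\to\kappa$. Its restrictions $F_n=F\res T_{z\res2n}$ are $C$-typical, and $(z\res(2n+2),F_{n+1})$ is a reply to $(z\res2n,F_n,z(2n))$. By (a) and induction on $n$,
\[ \Phi_{z\res(2n+2)}(F_{n+1})<\Phi_{z\res2n,\,z(2n)}(F_n)=\Phi_{z\res2n}(F_n)<\infty \]
for all $n$. This is an infinite descending sequence of ordinals, a contradiction.

Thus every Suslin set is determined. A set which is Suslin in $L(\RR)$ is Suslin in $V$, and all strategies belong to $L(\RR)$. Theorem \ref{kw}, applied in $L(\RR)$, now gives $L(\RR)\models\AD$.
\end{proof}

\begin{remark}
If the reals can be well-ordered, then every set of reals is Suslin and some set is not determined. In $\ZF+\DC$, Theorem \ref{main} then rules out systems of finite width on every $X$, however large. This applies for example to $X=V_{\lambda+1}$ in the model $L(V_{\lambda+1})$ of a universe with choice, for $\lambda$ uncountable.
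\end{remark}

\section{Determinacy and applications to reducibilities}\label{secapp}

From now on $X=\Bai$, and the sets to be compared are arbitrary sets of reals.

\subsection{Lipschitz antichains}

\begin{lemma}\label{lipanti}
If $\Li$ has finite width, then $\SLO^\W$ holds.
\end{lemma}

\begin{proof}
For sets $S_0,\dots,S_{m-1}$ put $[S_0,\dots,S_{m-1}]=\{k\conc x\mid k\in\omega,\ x\in S_{k\bmod m}\}$. By looking at the first digit one sees that $[S_0,\dots,S_{m-1}]\leq_\Li[T_0,\dots,T_{n-1}]$ if and only if each $S_i$ is $\Li$-reducible to some $T_j$. Hence an $\Li$-antichain $A,B,C$ gives the antichain
\[ [[A,B]],\quad[[A,C]],\quad[[B,C]],\quad[[A],[B],[C]], \]
and an antichain of size $n\geq4$ gives one of size $\binom n2>n$ by taking pairs. It is therefore enough to find an $\Li$-antichain of size three when $\SLO^\W$ fails.

Let $A\not\leq_\W B$ and $\neg B\not\leq_\W A$. We may assume that also $B\not\leq_\W A$. Indeed, if $B\leq_\W A$ then $A\not\leq_\W\neg B$, since otherwise $B\equiv_\W\neg B$ and $A\leq_\W B$. In that case the pair $(\neg B,A)$ has all three properties.

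If $B\not\leq_\Li\neg B$, then $[A,\neg A]$, $[B]$, $[\neg B]$ is an $\Li$-antichain. So assume $B\leq_\Li\neg B$. The three properties then hold with $A$ and $B$ interchanged, and we may assume $A\leq_\Li\neg A$ as well. Put $A'=[A]$, so that $A'\equiv_\W A$. If some $\ell\in\Li$ reduced $A'$ to $A$, then $x\mapsto\ell(0\conc x)$ would be a contraction reducing $A$ to $A$. By composition we would get a contraction reducing $A$ to $\neg A$, which is impossible because contractions have fixed points. Thus $A'\not\leq_\Li A$, and likewise $B'=[B]\not\leq_\Li B$. Since $A$ and $B$ are Wadge incomparable, $[A']$, $[B']$, $[A,B]$ is an $\Li$-antichain.
\end{proof}

\subsection{Reducibilities coded in $L(\RR)$}

The next lemma converts arbitrary reductions into Lipschitz ones. The function $J$ is obtained from an infinite chain of strategies, as in the Martin--Monk proof that the Wadge hierarchy is well-founded (see \cite{and07}). Write $J_0(x)(n)=J(x)(2n)$ and $J_1(x)(n)=J(x)(2n+1)$.

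\begin{lemma}\label{transfer}
Assume $L(\RR)\models\AD$, and let $U\colon\Bai\times\Bai\to\Bai$ belong to $L(\RR)$. There is a function $J\colon\Bai\to\Bai$ such that for all $p\in\Bai$, $A,B\subseteq\Bai$ and $C\subseteq\Bai\times\Bai$:
\begin{enumerate}[i)]
\item if $U_p$ reduces $J^{-1}(A)$ to $J^{-1}(B)$, then $A\leq_\Li B$;
\item if $(J_0(x),J_1(U_p(x)))\in C$ for all $x$, then $\pII$ has a winning strategy in $G(C)$;
\item if $(J_0(U_p(x)),J_1(x))\notin C$ for all $x$, then $\pI$ has a winning strategy in $G(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify reals with strategies for $\pI$, that is, with functions from ${}^{<\omega}\omega$ to $\omega$. Put $\varphi(x)=U(x_0,x)$. Define $J(x)(n)$ by recursion on $n$, simultaneously for all $x$, by
\[ J(x)(n)=x_1\bigl(J(\varphi(x))\res n\bigr). \]
Thus $J(x)$ is the response of the strategy $x_1$ to the real $J(\varphi(x))$. For each $p$ the set
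\[ H_p=\{(J(x),J(\varphi(x)))\mid x_0=p\} \]
belongs to $L(\RR)$. No strategy $\sigma$ for $\pI$ is winning in $G(H_p)$, because it loses against $J(\varphi(\pr{p,\sigma}))$. So $\pII$ has a winning strategy, and the function $\ell\in\Li$ which it induces satisfies
\begin{equation}\label{section}
\forall z\,\exists x\ \bigl(J(x)=z\ \wedge\ J(U_p(x))=\ell(z)\bigr).
\end{equation}
In the situation of i), this $\ell$ reduces $A$ to $B$.

For ii), given $a$ let $z=(a(0),0,a(1),0,\dots)$ and $b(n)=\ell(z)(2n+1)$. Then $b(n)$ depends only on $a\res(n+1)$, and $(a,b)\in C$ by \eqref{section}. This is a winning strategy for $\pII$.

For iii), given $b$ let $z=(0,b(0),0,b(1),\dots)$ and $a(n)=\ell(z)(2n)$. Then $a(n)$ depends only on $b\res n$, and $(a,b)\notin C$ by \eqref{section}. This is a winning strategy for $\pI$.
\end{proof}

The \emph{comparison game} of two ranked sets $(\rho,A)$ and $(\eta,B)$ is $G(C)$, where $C$ is the set of pairs $(u,v)$ satisfying \eqref{ranked}.

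\begin{theorem}[$\ZF+\DCR$]\label{comparison}
Let $\F$ be coded in $L(\RR)$. If $\F$ has finite width or $\SLO^\F$ holds, then all comparison games are determined.
\end{theorem}

\begin{proof}
Let $U\in L(\RR)$ code $\F$. The hypothesis holds for the system $U$. It remains true in $L(\RR)$, because $\leq_U$ is absolute between $L(\RR)$ and $V$. Theorem \ref{main}, applied in $L(\RR)$, gives $L(\RR)\models\AD$.

Assume $\SLO^U$, and let $J$ be given by Lemma \ref{transfer} for the function $U^*$, which also belongs to $L(\RR)$. Given $(\rho,A)$ and $(\eta,B)$, put
\[ \bA=(\rho\circ J_0,J_0^{-1}(A)),\qquad\bB=(\eta\circ J_1,J_1^{-1}(B)). \]
By Lemma \ref{elim}, either $\bA\leq_{U^*}\bB$ or $\neg\bB\leq_{U^*}\bA$. For the payoff $C$ of the comparison game, these two alternatives are exactly the hypotheses of parts ii) and iii) of Lemma \ref{transfer}. So the game is determined.

Assume instead that $U$ has finite width, and let $J$ be given by Lemma \ref{transfer} for $U$. By part i), the map $A\mapsto J^{-1}(A)$ sends $\Li$-antichains to $U$-antichains. So $\Li$ has finite width, and $\SLO^\W$ holds by Lemma \ref{lipanti}. Since $\W$ is coded in $L(\RR)$, the previous case applies.
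\end{proof}

\subsection{Reduction games}

Consider a reduction game $G_*$ in the sense of \cite{MR11} whose rules and interpretation function depend only on the play of $\pII$. We call such a game \emph{autonomous}. After identifying the moves of $\pII$ with natural numbers, it is given by a domain $Y\subseteq\Bai$, a set $Q\subseteq\Bai$ of legal plays for $\pII$, and a map $\iota\colon Q\to\Bai$. Player $\pII$ wins the run $(a,b)$ of $G_*(A,B)$ if and only if
\[ a\notin Y,\qquad\text{or}\qquad b\in Q\text{ and }(a\in A\iff\iota(b)\in B). \]
Let $\F_*$ be the set of functions on $Y$ induced by the legal strategies for $\pII$, and let $\AD(G_*)$ state that $G_*(A,B)$ is determined for all $A$ and $B$. The Lipschitz, Wadge, backtrack and eraser games are autonomous. So are the games for piecewise defined functions and for pointwise limits which are built from them in \cite[Section 4]{MR11}.

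\begin{corollary}[$\ZF+\DCR$]\label{games}
If $\AD^\Li$ holds, then $\AD(G_*)$ holds for every autonomous $G_*$. Conversely, suppose that $G_*$ is autonomous with $Y=\Bai$, that $\iota\in L(\RR)$, and that $\F_*$ contains the identity. Then $\AD(G_*)$ implies $\AD^\Li$.
\end{corollary}

\begin{proof}
The game $G_*(A,B)$ is the comparison game of $(\chi_Y,A\cap Y)$ and $(\chi_Q,\iota^{-1}(B))$. As $\AD^\Li$ implies $\SLO^\Li$, the first assertion follows from Theorem \ref{comparison}.

For the converse, a winning strategy for $\pII$ in $G_*(A,B)$ gives $A\leq_{\F_*}B$. Suppose that $\sigma$ is winning for $\pI$. A legal strategy inducing the identity provides a continuous $e\colon\Bai\to Q$ with $\iota(e(y))=y$ for all $y$. Sending $y$ to the response of $\sigma$ to $e(y)$ then reduces $\neg B$ to $A$ continuously. Hence $\SLO^{\F_*\cup\W}$ holds. The set $\F_*\cup\W$ is coded in $L(\RR)$, and Lipschitz games are comparison games, so Theorem \ref{comparison} gives $\AD^\Li$.
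\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By Theorem \ref{comparison}, each of i) and ii) implies iii). Conversely, iii) implies $\SLO^\Li$, and hence that $\Li$-antichains have at most two elements. Since $\Li\subseteq\F$, both i) and ii) follow. Finally, the Wadge game and the game $G^\W_\xi$ of \cite{MR11} are autonomous, have Borel rules and interpretation functions, and represent sets of functions containing the identity. So iv) and v) are equivalent to iii) by Corollary \ref{games}.
\end{proof}

Blass \cite{blass} characterized $\AD$ by a dichotomy involving graphs of continuous functions. Our results allow arbitrary projective functions, and more, in their place.

\begin{corollary}[$\ZF+\DCR$]
Let $\F\supseteq\Li$ be coded in $L(\RR)$. Then $\AD$ holds if and only if for every $C\subseteq\Bai\times\Bai$ there is an $f\in\F$ such that either $(x,f(x))\in C$ for all $x$, or $(f(x),x)\notin C$ for all $x$.
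\end{corollary}

\begin{proof}
A winning strategy in $G(C)$ induces such an $f$. Conversely, the condition implies $\SLO^\F$, hence $L(\RR)\models\AD$ as in the proof of Theorem \ref{comparison}. Given $C$, apply the condition to $\{(x,y)\mid(J_0(x),J_1(y))\in C\}$ and use Lemma \ref{transfer}.
\end{proof}

\section{Remaining cases}

Theorem \ref{main} gives determinacy for Suslin sets and for sets in $L(\RR)$. We have not shown that its hypothesis, or even $\SLO^\W$, implies full $\AD$ when $V\neq L(\RR)$. For the same reason Theorem \ref{second} is restricted to families coded in $L(\RR)$, since the proof of Lemma \ref{transfer} needs the games $G(H_p)$ to be determined.

\begin{question}
Assume $\ZF+\DC$. Does $\SLO^\F$ imply $\AD^\Li$ for every set of functions $\F$ which is a surjective image of $\Bai$?
\end{question}

The other limitation concerns the size of the antichains. Lemma \ref{product} uses lexicographic products of well-orders, and an infinite product of this kind is in general ill-founded. So when $\AD$ fails in $L(\RR)$ we obtain antichains of every finite size, but not an infinite one.

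\begin{question}
Assume $\ZF+\DC$. If the Wadge order has no infinite antichains, or no infinite descending chains, must $\AD$ hold in $L(\RR)$?
\end{question}

\end{document}
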